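\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Es}{\mathrm{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\oP}{o_{\mathrm P}(1)}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Absence of a spin glass phase in the fully asymmetric Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
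We study Glauber dynamics for $N$ Ising spins coupled by a random matrix with independent entries and no symmetry. At every positive temperature, and from every initial configuration, the magnetizations, overlaps and autocorrelations approach their mean-field values in a time that does not grow with $N$. The approximation holds uniformly over all later times. In particular the invariant measure is replica symmetric, and its autocorrelation function is the one predicted by Crisanti and Sompolinsky in 1988.
\end{abstract}

{\bf AMS Subject Classification (2020):} \texttt{82C44}, \texttt{60K35}, \texttt{60B20}.

\section{Introduction}

Let $X$ be an $N\times N$ random matrix with independent centered entries of variance $1/N$. We study the Markov process $s_t\in\{\pm1\}^N$ in which every spin is refreshed at rate one, spin $i$ taking the new value $\pm1$ with probability
\begin{equation}\label{glauber}
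\tfrac12\big(1\pm\phi((Xs_t)_i)\big),\qquad \phi(h)=\tanh(\beta h+b).
\end{equation}
Here $\beta$ is the inverse temperature and $b$ is an external field. For symmetric $X$ this is the Glauber dynamics of the Sherrington--Kirkpatrick spin glass, whose invariant measure breaks replica symmetry at low temperature \cite{Ton}. Synapses are not symmetric, and this led to the study of spin glasses with asymmetric couplings \cite{Par,HGS,Der,CS}. The process is then irreversible, and no usable formula for its invariant measure is known.

Crisanti and Sompolinsky \cite{CS} treated the fully asymmetric case by dynamical mean-field theory. They predicted that there is no spin glass phase at any temperature and derived an equation for the stationary autocorrelation. Closed equations for the individual magnetizations were found, for synchronous updates, by M\'ezard and Sakellariou \cite{MS}. The entropy production of the steady state was computed in \cite{AIS}. These derivations are not rigorous, and they send $N\to\infty$ before $t\to\infty$.

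On bounded time intervals, dynamical mean-field theory has been proved for Langevin dynamics \cite{BG,Gui,DLZ}, for Glauber dynamics \cite{Gru} and for neural networks in discrete time \cite{MoS}. Initial conditions that depend on the couplings are considered in \cite{Mac}, also on bounded intervals. Such results do not determine the invariant measure, which could be carried by traps that the process finds only after an exponentially long time. The all-time results that we know for related non-symmetric systems assume that the coupling is weak enough for the system to be globally stable. Examples are the linear equation $\dd u_t=(-u_t+gXu_t)\dd t+\dd B_t$ with $g<1$, whose stationary autocorrelation was computed by Erd\H{o}s, Kr\"uger and Renfrew \cite{EKR}, and Lotka--Volterra systems with a Lyapunov function \cite{GHN}. For \eqref{glauber}, by contrast, nearby copies driven by the same noise are expected to separate \cite{Der}.

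We prove the prediction of \cite{CS} for the invariant measure of the finite system, for all $\beta<\infty$, all $b$, and general entry distributions. More strongly, the mean-field description holds uniformly over all initial configurations and all large times, so the limits $N\to\infty$ and $t\to\infty$ commute. To our knowledge no rigorous description of this steady state was available at low temperature. We do not bound the mixing time in total variation, and we do not treat correlations between $x_{ij}$ and $x_{ji}$.

Our starting point is the method of \cite{EKR}. There the trace of a function of $X$ times a function of $X^*$ is obtained by placing the factors in a Hermitian block matrix that is linear in $X$, and differentiating in an auxiliary parameter. The answer is governed by the kernel $(\zeta_1\overline\zeta_2-S)^{-1}$, where $S$ is the matrix of variances. We apply this device to products of $X$ with diagonal matrices. Traces of convex functions of the block matrix concentrate so strongly that the resulting formula holds for all diagonal matrices at once, including those that depend on $X$. It therefore applies to the linearized dynamics along \emph{every} trajectory. As a consequence the magnetizations follow a deterministic flow from any initial configuration.

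It remains to exclude unexpected attractors of this flow. The same trace formula shows that the flow forgets a random rounding of its initial point to a spin configuration. Every attractor therefore has a basin containing at least as many configurations as the entropy of its magnetizations predicts. A first moment bound shows that a basin can be this large only if the local fields on the attractor are Gaussian. This forces the attractor to be the mean-field solution.

\section{Assumptions and Main Results}

\begin{assumption}\label{assum}
The matrix $X=(x_{ij})$ and the function $\phi$ satisfy the following:
\begin{enumerate}
\item[(1)] (Full asymmetry) The $x_{ij}$ are real, independent and centered, and $\E x_{ij}^2=1/N$ for $i\ne j$.
\item[(2)] (Moments) There are constants $C_p$ with $\E|x_{ij}|^p\le C_pN^{-p/2}$ for all $p,i,j,N$.
\item[(3)] (Positive temperature) $\phi:\R\to(-1,1)$ is smooth, and each of its derivatives is bounded.
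\end{enumerate}
\end{assumption}

The diagonal of $X$ may vanish. The process $s_t$ is irreducible. We write $\pi$ for its invariant measure and $m^\pi=\sum_\sigma\pi(\sigma)\sigma$ for the vector of stationary magnetizations. Expectation over the spins for fixed $X$ is denoted by $\Es$, or by $\Es_\sigma$ if $s_0=\sigma$. ``Almost surely'' refers to the sequence of matrices $X$, coupled arbitrarily for different $N$.

For vectors we set $\avg x=\frac1N\sum_ix_i$, $\avg{x,y}=\frac1N\sum_ix_iy_i$ and $\|x\|^2=\avg{|x|^2}$. Scalar functions act on vectors entrywise. For matrices, $\|A\|$ is the operator norm, $\tr_N=\frac1N\tr$, and $\|A\|_p^p=\frac1N\sum_{ij}|A_{ij}|^p$. Note that $\|A\|_p\le\|A\|$ for $p\ge2$.

Let $Z,Z'$ be independent standard Gaussians. For $p\in[0,1]$ and $c\in[-1,1]$ put
\[
F(h,p):=\E\,\phi\big(h+\sqrt{1-p}\,Z\big),\qquad f(c):=\E\,\phi(Z)\,\phi\big(cZ+\sqrt{1-c^2}\,Z'\big).
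\]
Expanding $\phi$ in Hermite polynomials shows that $f$ is a power series with nonnegative coefficients, with $f(1)<1$ and $f'(1)<\infty$. So $f$ is convex on $[0,1]$, and $f(c)\ge-|c|f(1)$. It follows that $f$ has a unique fixed point $q\in[0,1)$, and that
\begin{equation}\label{fprop}
f'(q)<1,\qquad f(c)>c\ \text{ on }[-1,q),\qquad f(c)<c\ \text{ on }(q,1].
\end{equation}
If $\phi$ is odd, then $q=0$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{assum} the following holds almost surely. For every sequence $t_N\to\infty$,
\begin{equation}\label{main}
\lim_{N\to\infty}\ \sup_{t\ge t_N}\ \max_{\sigma\in\{\pm1\}^N}\ \sup_{\|z\|\le1}\ \Es_\sigma\big|\avg{z,s_t-m^\pi}\big|=0 .
\end{equation}
Moreover $\|m^\pi\|^2\to q$ and $\|m^\pi-F(Xm^\pi,q)\|\to0$, and the empirical distribution of the entries of $Xm^\pi$ converges weakly to $\mathcal N(0,q)$.
\end{theorem}

\begin{remark}
The sequence $t_N$ may grow arbitrarily slowly, and $\sigma$ and $z$ may depend on $X$. Let $s,s'$ be independent copies of the process with arbitrary initial conditions, observed after time $t_N$, or two independent samples from $\pi$. Applying \eqref{main} twice gives $\avg{s,s'}\to q$ in probability. This is replica symmetry. If $s$ and $s'$ have the same law, then for each $k\ge1$
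\[
\frac1{N^k}\sum_{i_1,\dots,i_k}\Big(\Es\prod_{l=1}^k(s-m^\pi)_{i_l}\Big)^2=\Es\avg{s-m^\pi,s'-m^\pi}^k\to0 .
\]
Thus most $k$-tuples of spins are asymptotically independent with means given by $m^\pi$, uniformly in $t\ge t_N$.
\end{remark}

The second result identifies the autocorrelation function.

\begin{theorem}\label{thm:auto}
Let Assumption \ref{assum} hold. There is a unique function $R:[0,\infty)\to[q,1]$ with
\begin{equation}\label{CS}
R''=R-f(R),\qquad R(0)=1 .
\end{equation}
Almost surely, for every sequence $t_N\to\infty$,
\[
\lim_{N\to\infty}\ \sup_{t\ge t_N}\ \sup_{\tau\ge0}\ \max_{\sigma\in\{\pm1\}^N}\Es_\sigma\big|\avg{s_t,s_{t+\tau}}-R(\tau)\big|=0 .
\]
In particular $\avg{s_0,s_\tau}\to R(\tau)$ in probability for the stationary process.
\end{theorem}

\begin{remark}
By \eqref{energy} below, $R(\tau)-q$ decays with exponential rate $\sqrt{1-f'(q)}$. For odd $\phi$ this is $\sqrt{1-g^2}$ with $g=\E\phi'(Z)$, the rate found in \cite{EKR} for the linear equation. Here $g^2\le f(1)<1$ at every temperature.
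\end{remark}

Let $c_j(\sigma)$ be the rate at which $\sigma$ jumps to the configuration $\sigma^{(j)}$ with spin $j$ flipped. Irreversibility is measured by the entropy production rate
\[
\mathrm{EP}:=\sum_{\sigma,j}\pi(\sigma)c_j(\sigma)\log\frac{c_j(\sigma)}{c_j(\sigma^{(j)})}.
\]

\begin{corollary}\label{cor:EP}
Let Assumption \ref{assum} hold with $\phi(h)=\tanh(\beta h+b)$ and $x_{ii}=0$. Then almost surely
\[
\lim_{N\to\infty}\frac{\mathrm{EP}}N=\beta\,\E\phi'(Z)\int_0^\infty\ee^{-r}\big(1-R(r)\big)\,\dd r .
\]
\end{corollary}

These results will follow from the study of the \emph{mean-field equation}
\begin{equation}\label{MF}
\partial_tm_t=-m_t+\Phi(m_t),\qquad \Phi(m):=F(Xm,\|m\|^2),
\end{equation}
on the cube $Q:=[-1,1]^N$. It is the continuous time form of the equations in \cite{MS}. Since $\Phi$ maps $Q$ into itself, \eqref{MF} defines a smooth semiflow $\Psi_t:Q\to Q$. For spin configurations, $\Phi(\sigma)=\phi(X\sigma)$.

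By the moment method \cite[Section 2.3]{Tao} and Markov's inequality, the event
\[
\Omega_N:=\big\{\|X\|\le3,\ \max_{ij}|x_{ij}|\le N^{-2/5}\big\}
\]
has probability $1-O(N^{-D})$ for every $D$. Almost surely it holds for all large $N$. On this event $\Phi$ is $C$-Lipschitz and $\Psi_t$ is $\ee^{Ct}$-Lipschitz. Constants $C$ never depend on $N$.

\begin{theorem}\label{thm:flow}
Under Assumption \ref{assum} the following holds almost surely. For every sequence $T_N\to\infty$ and all sequences of points $m,m'\in Q$, we have $\avg{\Psi_{T_N}(m),\Psi_{T_N}(m')}\to q$, and the empirical distribution of $X\Psi_{T_N}(m)$ converges weakly to $\mathcal N(0,q)$.
\end{theorem}

We now state the four lemmas on which the proofs rest. Assumption \ref{assum} is in force throughout. A \emph{word} of length $k\ge0$ is a matrix
\[
W=D_kXD_{k-1}X\cdots XD_0,
\]
where the $D_r$ are real diagonal matrices of norm at most one. The first lemma is a time dependent form of the kernel of \cite{EKR}, expanded as a geometric series.

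\begin{lemma}[Trace formula]\label{lem:trace}
Almost surely, for all $k,l\ge0$,
\[
\sup_{W,\widetilde W}\Big|\tr_NW\widetilde W^T-\mathbf 1_{k=l}\prod_{r=0}^k\tr_ND_r\widetilde D_r\Big|\to0,\qquad \sup_W\|XW\|_3\to0 .
\]
The suprema run over all words $W$ and $\widetilde W$ of lengths $k$ and $l$.
\end{lemma}

We call a map $U:Q\to\mathbb C^N$ an \emph{observable} if $U=\Psi_t$, or if
\begin{equation}\label{obs}
U(m)=G\big(Xy(m),\|y(m)\|^2\big),\qquad y=\lambda\Psi_t+\lambda'\Psi_{t'},\quad\lambda,\lambda'\in\R,
\end{equation}
where $G(h,p)$ is $h$, or $\ee^{\ii h+p/2}$, or (only when $y=\Psi_t$) $F(h,p)$. All three functions solve
\begin{equation}\label{heat}
\partial_pG+\tfrac12\partial_h^2G=0 .
\end{equation}
Observables are $C$-Lipschitz, and if $U$ is an observable then so is $U\circ\Psi_r$. All estimates on observables are uniform for $t,t',\lambda,\lambda'$ in bounded sets.

\begin{lemma}[The spins follow the flow]\label{lem:follow}
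Almost surely, for every observable $U$ and every $T$,
\[
\sup_{t\le T}\ \max_\sigma\ \sup_{\|z\|\le1}\Es_\sigma\big|\avg{z,U(s_t)-U(\Psi_t(\sigma))}\big|\to0 .
\]
\end{lemma}

For $m\in Q$ let $\nu_m$ be the product measure on $\{\pm1\}^N$ with mean $m$.

\begin{lemma}[The flow forgets rounding]\label{lem:forget}
There is $\kappa>0$, depending only on $\phi$, such that almost surely, for every $T$,
\[
\limsup_{N\to\infty}\ \sup_{m\in Q}\ \Es_{\sigma\sim\nu_m}\|\Psi_T(\sigma)-\Psi_T(m)\|^2\le\ee^{-2\kappa T}.
\]
\end{lemma}

The last lemma counts pairs of initial configurations. Let $\gamma_\Gamma$ denote the centered Gaussian measure with covariance $\Gamma$. Fix $(a_k,t_k)\in\{1,2\}\times[0,\infty)$ for $k\le n$, and a bounded Lipschitz function $g:\{\pm1\}^2\times\R^n\to\R$. For a pair of configurations $\sigma=(\sigma^1,\sigma^2)$ let $y_k=\Psi_{t_k}(\sigma^{a_k})$ and $\Gamma(\sigma)=(\avg{y_k,y_l})_{k,l}$, and define
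\[
\Lambda(\sigma):=\big\langle g(\sigma,Xy_1,\dots,Xy_n)\big\rangle-\log\mathcal Z(\Gamma(\sigma)),\qquad
\mathcal Z(\Gamma):=\sum_{\omega\in\{\pm1\}^2}\int\ee^{g(\omega,x)}\gamma_\Gamma(\dd x).
\]

\begin{lemma}[Counting]\label{lem:count}
Almost surely, for all choices of $n$, $(a_k,t_k)$ and $g$,
\[
\limsup_{N\to\infty}\frac1N\log\sum_\sigma\ee^{N\Lambda(\sigma)}\le0 .
\]
\end{lemma}

The lemmas and Theorem \ref{thm:flow} are proved in Section \ref{sec:MF}. The randomness of $X$ enters only through $\Omega_N$ and Lemmas \ref{lem:trace} and \ref{lem:count}. In all other proofs we fix a sequence of matrices for which these hold.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $m^*:=\Psi_N(0)$. The sets $\Psi_T(Q)$ decrease in $T$. By Theorem \ref{thm:flow} the diameter of $\Psi_{T_N}(Q)$ tends to zero whenever $T_N\to\infty$. Hence
\begin{equation}\label{attract}
\lim_{T\to\infty}\limsup_{N\to\infty}\sup_{m\in Q}\|\Psi_T(m)-m^*\|=0,\qquad \sup_{r\ge0}\|\Psi_r(m^*)-m^*\|\to0 .
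\end{equation}
Since $\Psi_r(m^*)-m^*=r(\Phi(m^*)-m^*)+O(r^2)$, we get $\|\Phi(m^*)-m^*\|\to0$. With Theorem \ref{thm:flow} this proves the last three assertions for $m^*$ in place of $m^\pi$.

For $t\ge T$, the Markov property at time $t-T$ and Lemma \ref{lem:follow} with $U=\Psi_0$ give
\[
\Es_\sigma|\avg{z,s_t-m^*}|\le\sup_{m\in Q}\|\Psi_T(m)-m^*\|+o(1),
\]
uniformly in $t$, $\sigma$ and $\|z\|\le1$. So \eqref{main} holds for $m^*$. Averaging it over $\sigma\sim\pi$ yields $\|m^\pi-m^*\|\to0$, which completes the proof.
\end{proof}

\section{Mean-Field Equation}\label{sec:MF}

\subsection{Linearization and the trace formula}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
First let the diagonal matrices be deterministic. The expectation $\E\tr_NW\widetilde W^T$ is a sum over pairs of directed walks of lengths $k$ and $l$ with common endpoints. A pair contributes only if each directed edge is used at least twice. Its graph is connected, with $e\le(k+l)/2$ directed edges and $v\le e+1$ vertices. Pairs with $v$ vertices contribute $O(N^{v-1-(k+l)/2})$ in total. Up to an error $O(N^{-1/2})$ we may therefore assume that the graph is an oriented tree. A directed walk in an oriented tree is a simple path determined by its endpoints, so the two walks coincide. This gives
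\begin{equation}\label{mean1}
\E\tr_NW\widetilde W^T=\mathbf 1_{k=l}\prod_{r=0}^k\tr_ND_r\widetilde D_r+O(N^{-1/2}).
\end{equation}
The same count with fixed endpoints gives $\E(XW)_{ij}^2\le C/N$. For $i=j$ one uses that the graph contains a cycle, so that $v\le e$. Hence, for every signed partial permutation matrix $\Pi$,
\begin{equation}\label{mean2}
\E\tr_NXW\Pi^T=O(N^{-1/2}).
\end{equation}

Both traces have the form $\tr_NY_1\cdots Y_n$, where each $Y_r$ is $X$, $X^T$, or a deterministic matrix of norm at most one. After inserting identity matrices we may assume that $n\ge4$ is even. Following \cite{EKR}, we introduce a linearization with a parameter $\alpha\in[0,1]$ and make it Hermitian:
\[
\mathbf L_\alpha:=\sum_{r=1}^{n-1}E_{r,r+1}\otimes Y_r+\alpha E_{n,1}\otimes Y_n,\qquad \mathbf H_\alpha:=\mathbf L_\alpha+\mathbf L_\alpha^T .
\]
Here $E_{r,r'}$ are the $n\times n$ matrix units. A closed walk of length $n$ on the $n$-cycle that uses a given edge exactly once is a full turn. Therefore
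\[
\partial_\alpha|_{\alpha=0}\tr\mathbf H_\alpha^n=2n\tr Y_1\cdots Y_n .
\]
As $\tr\mathbf H_\alpha^n$ is a polynomial in $\alpha$ of degree at most $n$, this derivative is a fixed linear combination of its values at $n+1$ points of $[0,1]$.

Let $\chi$ be a convex Lipschitz function equal to $x^n$ on $[-6,6]$. On $\Omega_N$ we have $\mathbf H_\alpha^n=\chi(\mathbf H_\alpha)$. Since $\mathbf H_\alpha$ is affine in $X$, the function $X\mapsto N^{-1}\tr\chi(\mathbf H_\alpha)$ is convex, and it is $CN^{-1/2}$-Lipschitz for the Euclidean norm on the entries. We now use Talagrand's inequality as in \cite{GZ}. It states that a convex $L$-Lipschitz function of independent variables bounded by $K$ deviates from its mean by more than $\eps$ with probability at most $C\exp(-c\eps^2/(KL)^2)$; see \cite[Section 2.1]{Tao}. We apply it conditionally on $\max|x_{ij}|\le N^{-2/5}$, which preserves independence. By Cauchy--Schwarz and the bound on $\P(\Omega_N^c)$, the conditioning and the replacement of $x^n$ by $\chi$ change the means by $o(1)$. For fixed $\eps>0$ and large $N$ we obtain
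\[
\P\big(\Omega_N\cap\{|\tr_NY_1\cdots Y_n-\E\tr_NY_1\cdots Y_n|>\eps\}\big)\le C\exp(-c\eps^2N^{9/5}).
\]
There are only $\exp(CN\log N)$ choices of $\Pi$ and of diagonal matrices with entries in $N^{-1}\mathbb Z$. On $\Omega_N$, rounding the diagonal entries to this grid changes the traces by $O(1/N)$. A union bound and Borel--Cantelli now turn \eqref{mean1} into the first claim. They turn \eqref{mean2} into $\sup_{W,\Pi}|\tr_NXW\Pi^T|\to0$.

Finally let $A=XW$, and let $M$ be the number of entries with $|A_{ij}|>\eps$. Each row and column contains at most $C\eps^{-2}$ of them. We can therefore select $c\eps^2M$ of them in distinct rows and columns. If $\Pi$ carries their signs, then $\tr_NA\Pi^T\ge c\eps^3M/N$. Hence $M=o(N)$, and $\|A\|_3^3\le\eps\|A\|^2+\|A\|^3M/N\le C\eps+o(1)$.
\end{proof}

We will use the first claim in the form
\begin{equation}\label{diag}
\frac1N\sum_i\big|(XW\widetilde W^TX^T)_{ii}-\tr_NW\widetilde W^T\big|\to0,
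\end{equation}
uniformly over words of given lengths. To see this, let $D$ be the diagonal matrix of the signs of these differences, and apply the lemma to the pairs $(DXW,X\widetilde W)$ and $(W,\widetilde W)$.

\subsection{Changing one spin}

For $m,u\in Q$ define
\[
\mathcal L_uU(m):=\sum_{j=1}^N\sum_{\omega=\pm1}\frac{1+\omega u_j}2\Big[U\big(m+(\omega-m_j)e_j\big)-U(m)\Big].
\]
The generator of $s_t$ is $\mathcal LU(\sigma)=\mathcal L_{\Phi(\sigma)}U(\sigma)$. Given $m$ and a sign $\omega$, put $a_j=\omega-m_j$, and let $\delta U$ be the matrix whose $j$-th column is $U(m+a_je_j)-U(m)$. The next lemma says that $\mathcal L_u$ acts on observables as a first order operator.

\begin{lemma}\label{lem:gen}
For every observable $U$, uniformly in $m,u\in Q$ and $\omega$,
\[
\|\delta U\|\le C,\qquad \|\mathcal L_uU(m)-U'(m)(u-m)\|\to0 .
\]
If $U$ has the form \eqref{obs}, then also $\|\delta U\|_3\to0$.
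\end{lemma}

\begin{proof}
Let $y$ and $G$ be as in \eqref{obs}, and write $\widehat G(y)=G(Xy,\|y\|^2)$ and $U=\widehat G\circ y$. Denote the columns of $\delta y$ by $\delta_j$, and set
\[
A:=X\,\delta y,\qquad \eta_j:=\|y+\delta_j\|^2-\|y\|^2=2\avg{y,\delta_j}+\|\delta_j\|^2 .
\]
Since $y$ is Lipschitz, $\|\delta_j\|^2\le C/N$. Consequently
\begin{equation}\label{cols}
\sum_iA_{ij}^2\le C,\qquad \sum_j\eta_j^2\le\frac CN\big(1+\|\delta y\|^2\big).
\end{equation}
By Taylor's formula,
\begin{equation}\label{taylor1}
\delta U=\diag(\partial_hG)A+\mathcal E,\qquad|\mathcal E_{ij}|\le C(A_{ij}^2+|\eta_j|).
\end{equation}

\emph{Operator norm.} The matrix $(A_{ij}^2)$ has column sums at most $C$ and row sums at most $\|A\|^2$. By the Schur test its norm is at most $C\|A\|$. The rank one matrix $(|\eta_j|)_{ij}$ has norm $(N\sum_j\eta_j^2)^{1/2}$. Hence $\|\mathcal E\|\le C(1+\|\delta y\|)$. For $y=\Psi_t$ and $G=F$, equation \eqref{MF} gives
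\begin{equation}\label{deltaflow}
\partial_t\,\delta\Psi_t=(-1+D_tX)\,\delta\Psi_t+\mathcal E_t,\qquad\delta\Psi_0=\diag(a),
\end{equation}
where $D_t$ is a bounded diagonal matrix. Gronwall's lemma yields $\|\delta\Psi_t\|\le C$. It follows that $\|\delta y\|+\|\delta U\|\le C$ for all $y$ and $G$.

\emph{Comparison with words.} Let $J_t$ solve \eqref{deltaflow} without the term $\mathcal E_t$. Its Dyson series expresses $J_t$ as a sum of integrals of words, with total weight at most $C(Ct)^k/k!$ on length $k$. Lemma \ref{lem:trace} therefore gives $\|XJ_t\|_3\to0$. For $y=\Psi_t$ we have $A_{ij}^2\le(XJ_t)_{ij}^2+C|(A-XJ_t)_{ij}|$, because all entries are bounded. So
\[
\|\mathcal E_t\|_2\le C\|\delta\Psi_t-J_t\|_2+C\|XJ_t\|_3^{3/2}+CN^{-1/2}.
\]
A second use of Gronwall's lemma gives $\|\delta\Psi_t-J_t\|_2\to0$. Thus for general $y$ the matrix $\delta y$ is close in $\|\cdot\|_2$ to $\lambda J_t+\lambda'J_{t'}$. This implies $\|A\|_3\to0$, and then $\|\delta U\|_3\to0$ by \eqref{taylor1}. For $c\in[0,1]^N$ consider also the numbers
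\[
z_i:=\sum_jc_j\big(A_{ij}^2-\|\delta_j\|^2\big)=\big(X\,\delta y\diag(c)\,\delta y^TX^T\big)_{ii}-\tr_N\big(\delta y\diag(c)\,\delta y^T\big).
\]
They are bounded, and the same comparison together with \eqref{diag} gives $\avg{|z|}\to0$. Hence $\|z\|\to0$.

\emph{Cancellation of the second order.} We expand once more and use \eqref{heat}:
\[
\big(\delta U-\widehat G'(y)\,\delta y\big)_{ij}=\tfrac12(\partial_h^2G)_i\big(A_{ij}^2-\|\delta_j\|^2\big)+O\big(|A_{ij}|^3+|A_{ij}\eta_j|+\eta_j^2\big).
\]
Multiply by $c_j$ and sum over $j$. The first term gives $O(|z_i|)$. The sums $\sum_j|A_{ij}|^3$ are bounded and have average $\|A\|_3^3\to0$. The remaining terms give $O(N^{-1/2})$ by \eqref{cols}. With the notation $\mathcal RU:=(\delta U-U'(m)\diag(a))c$ we have shown that
\begin{equation}\label{chain}
\|\mathcal RU-\widehat G'(y)\,\mathcal Ry\|\to0 .
\end{equation}
In particular $\partial_t\mathcal R\Psi_t=(-1+\Phi'(\Psi_t))\mathcal R\Psi_t+o(1)$, with $\mathcal R\Psi_0=0$. Thus $\|\mathcal R\Psi_t\|\to0$, and then $\|\mathcal RU\|\to0$ by \eqref{chain}. Take $c_j=(1+\omega u_j)/2$ and sum over $\omega$. Since $\sum_\omega c_ja_j=u_j-m_j$, the lemma follows.
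\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:follow}]
Let $U_r=U\circ\Psi_r$. The semigroup property gives $\partial_rU_r(m)=U_r'(m)(\Phi(m)-m)$. By Lemma \ref{lem:gen},
\begin{equation}\label{backward}
\max_\sigma\|\mathcal LU_r(\sigma)-\partial_rU_r(\sigma)\|\to0 .
\end{equation}
By Dynkin's formula, $r\mapsto\avg{z,U_{t-r}(s_r)}$ is therefore a martingale plus a drift of size $o(1)$. The predictable quadratic variation grows at rate at most $C\sup\|\delta U_{t-r}\|^2\|z\|^2/N\le C/N$. Comparing $r=0$ with $r=t$ proves the lemma.
\end{proof}

\subsection{Random rounding}

\begin{proof}[Proof of Lemma \ref{lem:forget}]
Let $\sigma\sim\nu_m$. Starting from $m$, replace each coordinate $m_j$ by $\sigma_j$ at an independent exponential time of mean one. This defines a Markov process $\xi_r\in Q$ with generator $U\mapsto\mathcal L_\xi U(\xi)$, and $\Es\|\xi_r-\sigma\|^2\le\ee^{-r}$. For an observable $U$, Lemma \ref{lem:gen} gives $\|\Es U(\xi_r)-U(m)\|\to0$ for each fixed $r$. Letting $r\to\infty$ after $N\to\infty$, we obtain, uniformly in $m$,
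\begin{equation}\label{affine}
\|\Es U(\sigma)-U(m)\|\to0 .
\end{equation}

Consider any sequence of points $m$ and any subsequence of dimensions. By tightness and equicontinuity in $t$, there is a further subsequence along which, for all $t\le T$,
\[
\|\Psi_t(m)\|^2\to p_t,\qquad\Es\|\Psi_t(\sigma)-\Psi_t(m)\|^2\to w_t,
\]
and the empirical distribution of $X\Psi_t(m)$ converges to the law of a random variable $h_t$. By \eqref{affine} with $U=\Psi_t$, we have $\Es\|\Psi_t(\sigma)\|^2\to p_t+w_t$, so $p_t+w_t\le1$. The variance of $\|\Psi_t(\sigma)\|^2$ is $O(1/N)$ by the Efron--Stein inequality and \eqref{cols}. Now \eqref{affine} with $G=\ee^{\ii h+p/2}$ and $y=\lambda\Psi_t$ gives
\[
\big\|\Es\,\ee^{\ii\lambda X\Psi_t(\sigma)}-\ee^{-\lambda^2w_t/2}\,\ee^{\ii\lambda X\Psi_t(m)}\big\|\to0 .
\]
Let $i$ be a uniformly random index, independent of $\sigma$. By L\'evy's continuity theorem,
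\[
\big((X\Psi_t(m))_i,\ (X\Psi_t(\sigma))_i\big)\Longrightarrow\big(h_t,\ h_t+\sqrt{w_t}\,Z\big),
\]
with $Z$ independent of $h_t$. So the curves $\Psi_t(m)_i$ and $\Psi_t(\sigma)_i$ satisfy the hypotheses of Lemma \ref{lem:contract} in the appendix, which gives $w_T\le\ee^{-2\kappa T}$.
\end{proof}

\subsection{Counting initial configurations}

We use that the averaged density of a noisy trajectory factorizes over the rows of $X$. This observation underlies the large deviation results of \cite{BG,MoS} and the universality result of \cite{DLZ}.

\begin{proof}[Proof of Lemma \ref{lem:count}]
On $\{\|X\|\le3\}$, the function $\Lambda$ depends continuously on the times $t_k$, and on $g$ under bounded, locally uniform convergence. This continuity is uniform in $N$ and $\sigma$, so it suffices to treat countably many choices of the data. By Markov's inequality and Borel--Cantelli it is then enough to show, for fixed data, that
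\[
\E\,\mathbf 1_{\|X\|\le3}\sum_\sigma\ee^{N\Lambda(\sigma)}\le\ee^{o(N)}.
\]

Fix $\eps\in(0,1)$ and put $K=\lceil\max_kt_k/\eps\rceil$. Let $\zeta^a_l$ be independent standard Gaussian vectors, independent of $X$. Consider the noisy Euler scheme
\[
y^a_0=\sigma^a,\qquad h^a_l=Xy^a_l+\eps\zeta^a_l,\qquad y^a_{l+1}=(1-\eps)y^a_l+\eps F(h^a_l,\|y^a_l\|^2).
\]
Collect the vectors $h^a_l$ and $y^a_l$, for $a\in\{1,2\}$ and $0\le l\le K$, as the columns of $N\times d$ matrices $H$ and $Y$. Regard $g$ as a function on $\{\pm1\}^2\times\R^d$ that reads its $k$-th real argument from the column $(a_k,\lfloor t_k/\eps\rfloor)$. With $H_i$ the rows of $H$, set
\[
\Lambda_\eps(\sigma):=\frac1N\sum_ig(\sigma_i,H_i)-\log\mathcal Z\big(N^{-1}Y^TY+\eps^2\big).
\]
The event that all $\|\zeta^a_l\|\le2$ is independent of $X$ and has probability $1-o(1)$. On this event, if $\|X\|\le3$, the scheme stays within $C\eps$ of the flow. Then $\max_\sigma|\Lambda-\Lambda_\eps|$ tends to zero with $\eps$, uniformly in $N$. So it suffices to prove $\E\sum_\sigma\ee^{N\Lambda_\eps(\sigma)}\le\ee^{o(N)}$ for fixed $\eps$.

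For a deterministic $Y\in[-1,1]^{N\times d}$, let $\varrho_{i,Y}$ be the density of the $i$-th row of $XY$ plus an independent vector with law $\gamma_{\eps^2}$. In the scheme, $Y=Y(\sigma,H)$ is a function of $\sigma$ and $H$ alone, and $y^a_l$ uses only the earlier fields. Given $X$, the density of $H$ is therefore $\prod_i\gamma_{\eps^2}\big(H_i-(XY(\sigma,H))_i\big)$, where we identify Gaussian measures with their densities. The rows of $X$ are independent, so the unconditional density of $H$ is
\[
\prod_{i=1}^N\varrho_{i,Y(\sigma,H)}(H_i).
\]
Let $\Gamma\ge0$ be within distance $1/N$ of $N^{-1}Y^TY$. Replacing the $x_{ij}$ by Gaussians one at a time gives $\varrho_{i,Y}\le\gamma_{\Gamma+\eps^2}+CN^{-1/2}$. All moments of the rows of $XY$ are bounded, so also $\varrho_{i,Y}(x)\le C(1+|x|)^{-2d-2}$. Together,
\[
\varrho_{i,Y}(x)\le\gamma_{\Gamma+\eps^2}(x)+CN^{-1/4}(1+|x|)^{-d-1}.
\]
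The possible matrices $N^{-1}Y^TY$ have a $1/N$-net of at most $N^C$ matrices $\Gamma\ge0$. Split the integral over $H$ according to the nearest point of the net, insert the last bound, and extend each integral to all $H$. The integrals and the sum over $\sigma$ now factorize over $i$, and
\[
\E\sum_\sigma\ee^{N\Lambda_\eps(\sigma)}\le\ee^{o(N)}\sum_\Gamma\Big(\frac{\mathcal Z(\Gamma+\eps^2)+CN^{-1/4}}{\mathcal Z(\Gamma+\eps^2)}\Big)^N=\ee^{o(N)}.\qedhere
\]
\end{proof}

\subsection{Long time behavior}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
It is enough to prove the claims along a further subsequence of any given subsequence.

\emph{Step 1: A limiting pair of trajectories.} Put $m^{1,N}_t=\Psi_{T_N+t}(m)$, $m^{2,N}_t=\Psi_{T_N+t}(m')$ and $h^{a,N}_t=Xm^{a,N}_t$. For each $t\in\R$ these are defined when $N$ is large. In the norm $\|\cdot\|$ they are bounded and Lipschitz in $t$, uniformly in $N$. Pass to a subsequence along which $\|m^{a,N}_t\|^2\to p^a_t$ for all $a,t$, and the joint empirical distribution of every finite family of the vectors $h^{a,N}_t$ converges. The limits define a probability measure $\mu$ on $\R^{\{1,2\}\times\R}$, with coordinates $h^a_t$ whose norms in $L^2(\mu)$ are at most $3$. In $L^2(\mu)$ define the Lipschitz curves
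\begin{equation}\label{limit}
n^a_t:=F(h^a_t,p^a_t),\qquad m^a_t:=\int_0^\infty\ee^{-r}n^a_{t-r}\,\dd r .
\end{equation}
By Duhamel's formula for \eqref{MF} and approximation by Riemann sums, the empirical distributions of the $m^{a,N}_t$ and $h^{a,N}_t$ converge jointly to those of the $m^a_t$ and $h^a_t$. In particular
\[
\avg{m^{a,N}_t,m^{a',N}_{t'}}\to\Gamma^{aa'}_{tt'}:=\mu\big(m^a_tm^{a'}_{t'}\big),\qquad p^a_t=\Gamma^{aa}_{tt}.
\]
Let $\gamma$ be the centered Gaussian measure on $\R^{\{1,2\}\times\R}$ with covariance $\Gamma$. We will show that $\mu=\gamma$.

\emph{Step 2: An entropy inequality.} For $\omega\in\{\pm1\}^2$ put $\rho_t(\omega)=\frac14(1+\omega_1m^1_t)(1+\omega_2m^2_t)$. Let $g(\omega,h)$ be bounded, Lipschitz, and dependent on finitely many coordinates $h^{a_k}_{t_k}$. We claim that
\begin{equation}\label{entropy}
\limsup_{t\to-\infty}\ \mu\Big(\sum_\omega\rho_t(\omega)\big[g(\omega,h)-\log\rho_t(\omega)\big]\Big)\le\log\sum_\omega\gamma\big(\ee^{g(\omega,h)}\big).
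\end{equation}
Fix $t<\min_kt_k$. Let $\nu$ be the law of two independent roundings of $m^{1,N}_t$ and $m^{2,N}_t$. Lemma \ref{lem:count}, with the times $t_k-t$, and Jensen's inequality give
\[
\sum_\sigma\nu(\sigma)\Lambda(\sigma)-\frac1N\sum_\sigma\nu(\sigma)\log\nu(\sigma)\le o(1).
\]
Since $\nu$ is a product measure, the entropy term converges to $-\mu(\sum_\omega\rho_t\log\rho_t)$. In the first term we replace $\Psi_{t_k-t}(\sigma^{a_k})$ by $m^{a_k,N}_{t_k}$. By Lemma \ref{lem:forget} and the continuity of $\mathcal Z$, the error vanishes when $N\to\infty$ and then $t\to-\infty$. After the replacement the first term converges to $\mu(\sum_\omega\rho_tg)-\log\sum_\omega\gamma(\ee^g)$. This proves \eqref{entropy}.

Take $g(\omega,h)=\psi(h)$ and drop the nonnegative entropy. This gives $\mu(\psi)\le\log\gamma(\ee^\psi)+\log4$. By bounded approximation in $L^1(\mu+\gamma)$ the inequality extends to all bounded measurable $\psi$. Large multiples of the indicator of a $\gamma$-null set now show that $\mu\ll\gamma$.

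\emph{Step 3: Recurrence.} Let $\mathcal H\subset L^2(\mu)$ be the closed real span of the $m^a_t$. By the definition of $\gamma$, the map $m^a_t\mapsto h^a_t$ extends to a linear isometry $\mathcal W$ from $\mathcal H$ onto a Gaussian subspace of $L^2(\gamma)$. Since $\mu\ll\gamma$, the variables $\mathcal Wy$ are also defined $\mu$-almost everywhere.

By weak compactness and equicontinuity there are times $r_k\to-\infty$ such that, for both $a$ and all $t$,
\[
m^a_{r_k+t}\rightharpoonup\bar m^a_t\ \text{ weakly in }\mathcal H,\qquad\mu\big((m^a_{r_k+t}-\bar m^a_t)^2\big)\to w^a_t .
\]
We drop the index $a$ and put $\bar h_t=\mathcal W\bar m_t$ and $\bar p_t=\mu(\bar m_t^2)$. Then $p_{r_k+t}\to\bar p_t+w_t\le1$. For $Y=\ee^{\ii\mathcal Wy}$ with $y\in\mathcal H$, the formula for Gaussian characteristic functions gives
\[
\gamma\big(Y\ee^{\ii\lambda(h_{r_k+t}-\bar h_t)}\big)\to\gamma(Y)\,\ee^{-\lambda^2w_t/2}.
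\]
Such $Y$ span a dense subspace of $L^1(\gamma)$, so this holds for all $Y\in L^1(\gamma)$. Since $\mu\ll\gamma$, it also holds with $\mu$ in place of $\gamma$ for all bounded $Y$. Thus, under $\mu$ and jointly with any fixed random vector, $h_{r_k+t}-\bar h_t$ converges in law to an independent Gaussian $\sqrt{w_t}\,Z$. In particular, weakly in $L^2(\mu)$,
\[
n_{r_k+t}\rightharpoonup\E_Z F\big(\bar h_t+\sqrt{w_t}\,Z,\ \bar p_t+w_t\big)=F(\bar h_t,\bar p_t).
\]
The limit is again a Lipschitz curve. Passing to the weak limit in \eqref{limit} gives $\partial_t\bar m_t=-\bar m_t+F(\bar h_t,\bar p_t)$. Also $\mu(\bar h_t^2)\le9$ by Fatou's lemma. Lemma \ref{lem:contract} therefore applies to the curves $\bar m_t$ and $m_{r_k+t}$ on $[-T,0]$, and gives $w_0\le\ee^{-2\kappa T}$ for every $T$. Hence $m^a_{r_k}\to\bar m^a_0$ \emph{strongly} in $L^2(\mu)$.

\emph{Step 4: The fields are Gaussian.} By Step 3, $\rho_{r_k}$ converges in $\mu$-probability to a limit $\bar\rho$, which we choose to be a probability vector at every point. Letting $t=r_k$ in \eqref{entropy} gives
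\[
\mu\Big(\sum_\omega\bar\rho(\omega)\big[g(\omega,h)-\log\bar\rho(\omega)\big]\Big)\le\log\sum_\omega\gamma\big(\ee^{g(\omega,h)}\big).
\]
As before this extends to all bounded measurable $g$. Choose $g=\psi+\log(\bar\rho+\eps)$. The left side is then at least $\mu(\psi)$, and the right side equals $\log\gamma(\ee^\psi)+\log(1+4\eps)$. So $\mu(\psi)\le\log\gamma(\ee^\psi)$ for all bounded $\psi$. Applying this to small multiples of $\pm\psi$ yields $\mu=\gamma$.

\emph{Step 5: The covariance.} Since $\mu=\gamma$, the definitions of $F$ and $f$ give $\mu(n^a_tn^{a'}_{t'})=f(\Gamma^{aa'}_{tt'})$. By \eqref{limit},
\[
\Gamma^{aa'}_{tt'}=\int_0^\infty\!\!\int_0^\infty\ee^{-r-r'}f\big(\Gamma^{aa'}_{t-r,t'-r'}\big)\,\dd r\,\dd r' .
\]
The number $M=\sup|\Gamma|\le1$ satisfies $M\le f(M)$, so $M\le q$ by \eqref{fprop}. On $[-q,q]$ we have $|f'|\le f'(q)$, and therefore $\sup|\Gamma-q|\le f'(q)\sup|\Gamma-q|$. Hence $\Gamma\equiv q$. In particular $\Gamma^{12}_{00}=q$ and $h^1_0$ has law $\mathcal N(0,q)$, which are the two claims.
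\end{proof}

\section{Proof of Theorem \ref{thm:auto} and Corollary \ref{cor:EP}}

In this section the initial law is arbitrary and $t=t_N$ is any sequence tending to infinity. We write $\oP$ for a quantity that tends to zero in probability with respect to the spins. Put
\[
K_\tau(\sigma):=\avg{\sigma,\Psi_\tau(\sigma)} .
\]

\begin{proof}[Proof of Theorem \ref{thm:auto}]
We start with uniqueness for \eqref{CS}. By \eqref{fprop}, a solution with values in $[q,1]$ is convex. Being bounded, it decreases to a fixed point of $f$, which must be $q$, and $R'\to0$. Multiplying \eqref{CS} by $R'$ and integrating gives
\begin{equation}\label{energy}
R'=-\Big(2\int_q^R\big(c-f(c)\big)\,\dd c\Big)^{1/2}.
\end{equation}
This determines $R'(0)$, and hence $R$. Existence is obtained below.

We next show that $K_\tau(s_t)=R(\tau)+\oP$ for fixed $\tau$. Let $U$ be the observable \eqref{obs} with $G=\ee^{\ii h+p/2}$ and $y=\lambda\Psi_0+\lambda'\Psi_\tau$. By \eqref{attract} and Theorem \ref{thm:flow}, $\avg{U(m^*)}\to1$. Apply Lemma \ref{lem:follow} on $[t-T,t]$, with $z$ the constant vector, and let $T\to\infty$ using \eqref{attract}. This gives $\avg{U(s_t)}=1+\oP$ for all $\lambda,\lambda'$. In other words, the empirical characteristic function of $(Xs_t,X\Psi_\tau(s_t))$ is asymptotically that of the centered Gaussian whose covariance is the Gram matrix of $s_t$ and $\Psi_\tau(s_t)$. All these distributions have bounded second moments. The comparison therefore extends to continuous test functions of at most linear growth, and we obtain
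\begin{align}
\avg{\Phi(s_t),\Phi(\Psi_\tau(s_t))}&=f(K_\tau(s_t))+\oP,\label{gauss1}\\
\avg{\Phi(s_t),X\Psi_\tau(s_t)}&=\E\phi'(Z)\,K_\tau(s_t)+\oP.\label{gauss2}
\end{align}

Now let $U_\tau$ be either $\Phi\circ\Psi_\tau$ or $X\Psi_\tau$, and put $B_\tau(\sigma)=\avg{\sigma,U_\tau(\sigma)}$. When spin $j$ changes by $a_j$, the function $B_\tau$ changes by
\[
\avg{\sigma,(\delta U_\tau)e_j}+\frac{a_j}N\big(U_\tau(\sigma)_j+(\delta U_\tau)_{jj}\big).
\]
By Lemma \ref{lem:gen} the squares of these increments sum to $O(1/N)$, and $\frac1N\sum_j|(\delta U_\tau)_{jj}|\le\|\delta U_\tau\|_3\to0$. With \eqref{backward} this gives
\[
\mathcal LB_\tau=\partial_\tau B_\tau-B_\tau+\avg{\Phi,U_\tau}+o(1).
\]
Dynkin's formula for $u\mapsto\ee^{u-t}B_{\tau+t-u}(s_u)$ on $[t-T,t]$ now yields, for fixed $T$,
\begin{equation}\label{dynkin}
B_\tau(s_t)=\int_0^T\ee^{-r}\avg{\Phi(s_{t-r}),U_{\tau+r}(s_{t-r})}\,\dd r+O(\ee^{-T})+\oP .
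\end{equation}
For $U_\tau=\Phi\circ\Psi_\tau$, equation \eqref{MF} gives $K_\tau=\ee^{-\tau}+\int_0^\tau\ee^{u-\tau}B_u\,\dd u$. Combining this with \eqref{gauss1} and \eqref{dynkin}, we arrive at
\begin{equation}\label{closed}
K_\tau(s_t)=\ee^{-\tau}+\int_0^\tau\!\!\int_0^T\ee^{u-\tau-r}f\big(K_{u+r}(s_{t-r})\big)\,\dd r\,\dd u+O(\ee^{-T})+\oP .
\end{equation}

Let $R_-(\tau)$ be the largest and $R_+(\tau)$ the smallest number such that
\[
R_-(\tau)-\oP\le K_\tau(s_t)\le R_+(\tau)+\oP
\]
for all initial laws and all sequences $t\to\infty$. These functions are Lipschitz, because $|\partial_\tau K_\tau|\le2$. Let $c_-=\inf R_-$. Then \eqref{closed} implies $c_-\ge\min_{[c_-,1]}f$. If $c_-<q$, this minimum exceeds $c_-$, by \eqref{fprop} and because $f\ge q$ on $[q,1]$. So $q\le R_-\le R_+\le1$. The operator
\[
(\mathcal TR)(\tau):=\ee^{-\tau}+\int_0^\tau\!\!\int_0^\infty\ee^{u-\tau-r}f(R(u+r))\,\dd r\,\dd u
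\]
preserves the set of functions with values in $[q,1]$ and is monotone on it. By \eqref{closed} and dominated convergence, $\mathcal TR_-\le R_-$ and $R_+\le\mathcal TR_+$. Iterating,
\[
\mathcal T^nq\le R_-\le R_+\le\mathcal T^n1 .
\]
The outer sequences converge monotonically to fixed points of $\mathcal T$. Differentiating twice shows that each fixed point solves \eqref{CS}. This proves existence, and uniqueness gives $R_-=R_+=R$.

To obtain uniformity in $\tau$ it suffices to consider sequences $\tau_N$ with a limit in $[0,\infty]$. If the limit is finite, Lemma \ref{lem:follow} applied at time $t$ with $z=s_t$ gives
\[
\avg{s_t,s_{t+\tau_N}}=K_{\tau_N}(s_t)+\oP=R(\tau_N)+\oP .
\]
If it is infinite, two applications of \eqref{main} give $\avg{s_t,s_{t+\tau_N}}=\avg{s_t,m^\pi}+\oP=q+\oP$, while $R(\tau_N)\to q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:EP}]
Since $x_{jj}=0$, we have $\log(c_j(\sigma)/c_j(\sigma^{(j)}))=-2\sigma_j(\beta(X\sigma)_j+b)$. Also $-2\sigma_jc_j(\sigma)=\Phi(\sigma)_j-\sigma_j$, and this has mean zero under $\pi$. For the stationary process it follows that
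\[
\frac{\mathrm{EP}}N=\beta\,\Es\avg{\Phi(s_t)-s_t,Xs_t}.
\]
By \eqref{gauss2}, $\avg{\Phi(s_t),Xs_t}\to\E\phi'(Z)$ in probability. By \eqref{dynkin} with $U_\tau=X\Psi_\tau$ and $\tau=0$, together with \eqref{gauss2}, we get $\avg{s_t,Xs_t}\to\E\phi'(Z)\int_0^\infty\ee^{-r}R(r)\,\dd r$ in probability. Both quantities are bounded, so their expectations converge as well.
\end{proof}

\appendix
\section{Contraction Lemma}

Let $\theta^2$ be the supremum of $\E\phi(Y)^2$ over all random variables with $\E Y^2\le10$. Since $|\phi|$ is bounded away from one on compact sets, Chebyshev's inequality gives $\theta<1$. We put $\kappa:=1-\theta$. In this appendix $\|\cdot\|$ and $\avg{\cdot,\cdot}$ refer to the $L^2$ space of a probability space, which may depend on $k$.

\begin{lemma}\label{lem:contract}
For each $k$ let $m^k,\widetilde m^k:[0,T]\to L^2$ be $C^1$ curves with
\[
\partial_tm^k_t=-m^k_t+n^k_t,\qquad\partial_t\widetilde m^k_t=-\widetilde m^k_t+\widetilde n^k_t,\qquad n^k_t=F(h^k_t,\|m^k_t\|^2),
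\]
where $|m^k_t|,|\widetilde m^k_t|,|\widetilde n^k_t|\le1$ and $\|h^k_t\|\le3$. Suppose that for every $t$, as $k\to\infty$,
\begin{gather*}
\|m^k_t\|^2\to p_t,\qquad\|\widetilde m^k_t-m^k_t\|^2\to w_t\le1-p_t,\\
(h^k_t,\widetilde n^k_t)\Longrightarrow\big(h_t,\ F(h_t+\sqrt{w_t}\,Z,\ p_t+w_t)\big),
\end{gather*}
with $Z$ independent of $h_t$. Then $w_T\le\ee^{-2\kappa T}$.
\end{lemma}

\begin{proof}
We compare the distance $d^k=\|\widetilde m^k-m^k\|$ with the square root of $v^k=1-\|m^k\|^2$. By Jensen's inequality $\|n^k\|\le\theta$, so
\[
\tfrac12\partial_tv^k=1-v^k-\avg{m^k,n^k}\ge\kappa-v^k .
\]
Hence $v^k_t\ge\kappa(1-\ee^{-2t})$. For $t>0$ put $\lambda^k=\big((\theta^2-\|n^k\|^2)/v^k\big)^{1/2}$. By Cauchy--Schwarz,
\[
\avg{m^k,n^k}+\lambda^kv^k\le\|m^k\|\,\|n^k\|+\sqrt{1-\|m^k\|^2}\,\sqrt{\theta^2-\|n^k\|^2}\le\theta .
\]
Since $v^k\le1$, it follows that
\begin{equation}\label{vgrow}
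\partial_t\log\sqrt{v^k}\ge\lambda^k-1+\kappa .
\end{equation}

Fix $t>0$ and write $p=p_t$, $v=1-p$ and $w=w_t$. Expand $\phi(h+\sqrt v\,x)=\sum_l\alpha_l(h)H_l(x)$ in normalized Hermite polynomials. Then $\alpha_0(h)=F(h,p)$, and by Mehler's formula
\[
F(h+\sqrt w\,Z,\ p+w)=\sum_{l\ge0}\alpha_l(h)\,(w/v)^{l/2}H_l(Z).
\]
Since $w\le v$ and $\E(h_t+\sqrt v\,Z)^2\le10$, we get
\[
\lim_k\|\widetilde n^k_t-n^k_t\|^2=\sum_{l\ge1}(w/v)^l\,\E\alpha_l(h_t)^2\le\frac wv\big(\theta^2-\E\alpha_0(h_t)^2\big)=\lim_k(\lambda^k_td^k_t)^2 .
\]
Therefore $\partial_td^k\le(\lambda^k-1)d^k+\eps^k$ almost everywhere, where $0\le\eps^k_t\le2$ and $\eps^k_t\to0$ for each $t>0$. Together with \eqref{vgrow} this gives
\[
\partial_t\frac{d^k}{\sqrt{v^k}}\le-\kappa\frac{d^k}{\sqrt{v^k}}+\frac{\eps^k}{\sqrt{v^k}} .
\]
Integrate over $[t_0,T]$ with $t_0>0$ and let $k\to\infty$. By dominated convergence,
\[
w_T\le\frac{w_T}{1-p_T}\le\ee^{-2\kappa(T-t_0)}\frac{w_{t_0}}{1-p_{t_0}}\le\ee^{-2\kappa(T-t_0)} .
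\]
Letting $t_0\to0$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIS} M.~Aguilera, M.~Igarashi, and H.~Shimazaki. Nonequilibrium thermodynamics of the asymmetric Sherrington--Kirkpatrick model. \emph{Nat. Commun.} 14, 2023.

\bibitem{BG} G.~Ben~Arous and A.~Guionnet. Large deviations for Langevin spin glass dynamics. \emph{Probab. Theory Related Fields} 102, 1995.

\bibitem{CS} A.~Crisanti and H.~Sompolinsky. Dynamics of spin systems with randomly asymmetric bonds: Ising spins and Glauber dynamics. \emph{Phys. Rev. A} 37, 1988.

\bibit{DLZ} A.~Dembo, E.~Lubetzky, and O.~Zeitouni. Universality for Langevin-like spin glass dynamics. \emph{Ann. Appl. Probab.} 31, 2021.

\bibitem{Der} B.~Derrida. Dynamical phase transition in non-symmetric spin glasses. \emph{J. Phys. A} 20, 1987.

\bibitem{EKR} L.~Erd\H{o}s, T.~Kr\"uger, and D.~Renfrew. Power law decay for systems of randomly coupled differential equations. \emph{SIAM J. Math. Anal.} 50, 2018.

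\bibitem{Gru} M.~Grunwald. Sanov results for Glauber spin-glass dynamics. \emph{Probab. Theory Related Fields} 106, 1996.

\bibitem{GHN} M.-Y.~Gueddari, W.~Hachem, and J.~Najim. Elliptic approximate message passing and an application to theoretical ecology. arXiv:2402.08271.

\bibitem{Gui} A.~Guionnet. Averaged and quenched propagation of chaos for spin glass dynamics. \emph{Probab. Theory Related Fields} 109, 1997.

\bibitem{GZ} A.~Guionnet and O.~Zeitouni. Concentration of the spectral measure for large matrices. \emph{Electron. Commun. Probab.} 5, 2000.

\bibitem{HGS} J.~A.~Hertz, G.~Grinstein, and S.~A.~Solla. Irreversible spin glasses and neural networks. In \emph{Heidelberg Colloquium on Glassy Dynamics}, Lecture Notes in Physics 275, Springer, 1987.

\bibitem{Mac} J.~MacLaurin. An emergent autonomous flow for mean-field spin glasses. \emph{Probab. Theory Related Fields} 180, 2021.

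\bibitem{MS} M.~M\'ezard and J.~Sakellariou. Exact mean-field inference in asymmetric kinetic Ising systems. \emph{J. Stat. Mech.}, L07001, 2011.

\bibitem{MoS} O.~Moynot and M.~Samuelides. Large deviations and mean-field theory for asymmetric random recurrent neural networks. \emph{Probab. Theory Related Fields} 123, 2002.

\bibitem{Par} G.~Parisi. Asymmetric neural networks and the process of learning. \emph{J. Phys. A} 19, 1986.

\bibitem{Tao} T.~Tao. \emph{Topics in Random Matrix Theory}. Graduate Studies in Mathematics 132, American Mathematical Society, 2012.

\bibitem{Ton} F.~L.~Toninelli. About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model. \emph{Europhys. Lett.} 60, 2002.

\end{thebibliography}
\end{document}
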